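\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf 1}

\title{A local lemma for positional games:\\
the weak Neighborhood Conjecture and the degree game}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Maker and Breaker alternately claim vertices of a hypergraph in which every edge has at most $n$ vertices and meets at most $\Gamma$ edges. We prove that Breaker can claim at least $|e|/2-O(\sqrt{n\log\Gamma})$ vertices of every edge $e$, however many edges there are. This settles two problems of Beck. First, there is an absolute constant $c>1$ such that Breaker wins the Maker--Breaker game on every $n$-uniform hypergraph ($n\ge2$) of maximum degree at most $c^n$. The previous bound was $n/2$. Second, in the degree game on any $d$-regular graph, Breaker can secure $d/2-O(\sqrt{d\log d})$ edges at every vertex. The previous bound was $d/3-o(d)$. We also determine, for every bias $(p:q)$, the share of each edge that can be guaranteed under a local hypothesis.
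\end{abstract}

\section{Introduction}

Let $\mathcal H=(V,E)$ be a finite hypergraph. Maker and Breaker alternately claim free vertices, Maker first, until none remain. We write $M$ and $B$ for the sets they have claimed. In the \emph{Maker--Breaker game}, Breaker wins if he claims a vertex of every edge. In discrepancy versions, he tries to claim his fair share of every edge. All logarithms are natural.

\subsection{Previous results}

The standard criteria for these games depend on the total number of edges. Erd\H os and Selfridge~\cite{ES} proved that Breaker wins on an $n$-uniform hypergraph if $|E|<2^{n-1}$. Alon, Krivelevich, Spencer and Szab\'o~\cite{AKSS} showed that he can claim $n/2\pm O(\sqrt{n\log(2|E|)})$ vertices of every edge. Biased versions are due to Beck~\cite[Theorem~17.5]{Beck} and to Mao, Wei and Yang~\cite{MWY}. All of these are game analogues of the union bound.

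For colorings, the Lov\'asz Local Lemma~\cite{EL} replaces $|E|$ by the number of edges that a single edge meets. Whether this can be done for games is a central question of the subject. It has two well-known forms.

\paragraph{The Neighborhood Conjecture.}
Beck~\cite[Open Problem~9.1]{Beck} asked for a local Erd\H os--Selfridge theorem, in several versions of decreasing strength. Gebauer~\cite{Geb} disproved the strongest version. She, and then Gebauer, Szab\'o and Tardos~\cite{GST}, constructed $n$-uniform hypergraphs of maximum degree $O(2^n/n)$ on which Maker wins. The weak version asks whether Breaker wins whenever the maximum degree is at most $c^n$, for some absolute constant $c>1$; see also~\cite[Section~1.3]{GST}. To our knowledge, the best sufficient condition so far was maximum degree at most $n/2$, which comes from the pairing strategy of Hales and Jewett~\cite{HJ}.

\paragraph{The degree game.}
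Here the players claim edges of a $d$-regular graph, and Breaker wants many edges at every vertex. A pairing gives him $\lfloor d/4\rfloor$. Beck~\cite[Open Problem~16.1]{Beck} asked whether $1/4$ can be improved, and whether $d/2-o(d)$ is possible. He placed this problem first among his seven ``most humiliating'' open problems. A folklore conjecture predicts $d/2-O(\sqrt{d\log d})$; see~\cite[Conjecture~5]{Gy}. Gy\H orffy~\cite{Gy} obtained $\lfloor d/3\rfloor$ for hypercubes and some other families. The best general result is due to Chen, Chen and Yang~\cite{CCY}. For large $d$ they obtained $d/3-\sqrt{d\log d}$, and more generally $d/(r+1)-\sqrt{d\log d}$ on hypergraphs of fixed rank $r$ and minimum degree $d$.

\subsection{New results}

For $\Gamma\ge2$, call $\mathcal H$ \emph{$\Gamma$-local} if every edge meets at most $\Gamma$ edges, itself included.

\begin{theorem}\label{thm:main}
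There is an absolute constant $C$ with the following property. For every $\Gamma$-local hypergraph and every $0<\varepsilon\le1$, Breaker has a strategy such that, after each of his moves and at the end of the game,
\[
 |M\cap e|\le(1+\varepsilon)|B\cap e|+\frac{C\log\Gamma}{\varepsilon}
 \qquad\text{for every edge }e.
\]
\end{theorem}

\begin{corollary}[Weak Neighborhood Conjecture]\label{cor:nc}
There is an absolute constant $c>1$ such that, for every $n\ge2$, Breaker wins the Maker--Breaker game on every $n$-uniform hypergraph of maximum degree at most $c^n$.
\end{corollary}

\begin{corollary}\label{cor:disc}
There is an absolute constant $C'$ such that, on every $\Gamma$-local hypergraph whose edges have size at most $n$, Breaker can finish with
\[
 |B\cap e|\ge |e|/2-C'\sqrt{n\log\Gamma}\qquad\text{for every edge }e.
\]
\end{corollary}

The order of this error term is optimal for $n^2\le\Gamma\le2^n$; see Section~\ref{sec:remarks}.

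\begin{corollary}[Degree game]\label{cor:degree}
In the degree game on any hypergraph of rank at most $r$ and minimum degree $d\ge1$, where $r\ge2$, Breaker can secure $d/2-C'\sqrt{d\log(rd)}$ edges at every vertex. In particular, he can secure $d/2-O(\sqrt{d\log d})$ on every $d$-regular graph with $d\ge2$.
\end{corollary}

On regular graphs the main term $d/2$ is best possible, since Breaker gets at most half of all edges.

In the \emph{$(p:q)$ game}, Breaker claims $p$ vertices per turn and Maker claims $q$. Either player may start. The global criteria of~\cite{Beck,MWY} give Breaker the share $p/(p+q)$ of each edge. Under a local hypothesis, this share survives exactly when $q$ divides $p$.

\begin{theorem}\label{thm:biased}
Let $p,q$ be positive integers, let $k=\lfloor p/q\rfloor$, and consider the $(p:q)$ game.
\begin{enumerate}
\item[(a)] On every $\Gamma$-local hypergraph whose edges have size at most $n$, Breaker can finish with $|B\cap e|\ge\frac{k}{k+1}|e|-O_{p,q}(\sqrt{n\log\Gamma})$ for every edge $e$.
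\item[(b)] For every $n$, on a hypergraph consisting of sufficiently many disjoint edges of size $n$, Maker can claim $\lfloor n/(k+1)\rfloor$ vertices of some edge.
\end{enumerate}
\end{theorem}

\subsection{Outline of the proof}

Every edge $e$ has an account $a_e$. It decreases when Maker plays in $e$ and increases when Breaker answers in $e$. Breaker maintains the inequality
\[
 \sum_e a_e\pi_e\ge\Psi_F(\pi)\qquad\text{for \emph{all} }\pi\in\mathbb R_{\ge0}^E,
\]
where $F$ is the set of free vertices and $\Psi_F$ is concave, nonnegative, and at most $O(\varepsilon^{-1}\log\Gamma)\sum_e\pi_e$. When Maker claims $x$, Breaker looks at the weight $\pi$ for which the inequality is most endangered. As in the Erd\H os--Selfridge strategy, he answers with a vertex $y$ of large $\pi$-weight. The vertex $y$ may be far from $x$.

There are two difficulties, and $\Psi_F$ has one term for each. First, the answer must work for all weights at once, not just for $\pi$. This is ensured by a multiscale entropy, whose concavity yields a Harnack-type inequality (Section~\ref{sec:entropy}). Second, there may be no suitable $y$ as heavy as $x$. This loss is prepaid by a term defined through an optimal clustering of $F$ (Section~\ref{sec:potential}).

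The use of a convex invariant with an entropy term is in the spirit of Blackwell approachability~\cite{Bla} and of regularization in online learning. The growth estimate for clusters is a form of the familiar ball-growing argument (see, e.g.,~\cite{Awe}). The proof is self-contained.

\section{A multiscale entropy}\label{sec:entropy}

Fix a $\Gamma$-local hypergraph $(V,E)$ with $V\neq\emptyset$. By adding singleton edges, we may assume that for every $x\in V$ the set $E_x=\{e\in E:x\in e\}$ is nonempty.

Take the intersection graph on $E$, choose one member of each component, and join the chosen members by a path. Let $\dist$ be the distance in the resulting connected graph. All diameters refer to this metric, and $\diam\emptyset=0$. Let $N(e,r)=\{g\in E:\dist(e,g)\le r\}$ and $L=\log(\Gamma+2)$. Then
\[
 \diam E_x\le1,\qquad |N(e,r)|\le\exp(rL),\qquad L\le2\log\Gamma.
\]

A \emph{weight} is a vector $\pi\in\mathbb R_{\ge0}^E$. It is \emph{positive} if all its coordinates are positive. Inequalities between vectors are coordinatewise. For $S\subseteq E$, let $\pi(S)=\sum_{e\in S}\pi_e$, and let $\pi_S$ be the weight that agrees with $\pi$ on $S$ and vanishes elsewhere. Put
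\[
 |\pi|=\pi(E),\qquad\text{and}\qquad \pi(x)=\pi(E_x)\quad\text{for }x\in V.
\]
A function $\Phi$ on weights is \emph{homogeneous} if $\Phi(t\pi)=t\Phi(\pi)$ for all $t\ge0$. A homogeneous function is concave if and only if it is superadditive.

We shall often use that, for $u,v,z\ge0$ and $0<t\le1$,
\begin{equation}\label{eq:square}
 \sqrt u\le\sqrt v+\sqrt z\quad\Longrightarrow\quad u\le(1+t)v+\frac2t\,z.
\end{equation}

Fix an even integer $\rho$ so large that $b=2\rho+3$ and $\theta=2(\log b)/\rho$ satisfy
\begin{equation}\label{eq:constants}
 2b^{-1/2}\le\tfrac14,\qquad 12\,\theta^2b^{3/2}\le\tfrac18.
\end{equation}
These are absolute constants, and $\theta\ge2/\rho$. Let
\[
 \mathcal R=\{kb^j:\ j\ge0,\ 1\le k\le\rho+1\},\qquad
 C_0=\sum_{r\in\mathcal R}r^{-1/2}<\infty,
\]
where $j$ and $k$ are integers. Define
\[
 H(\pi)=\sum_{r\in\mathcal R}r^{-3/2}\sum_{e\in\supp\pi}\pi_e\log\frac{\pi(N(e,r))}{\pi_e}.
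\]
For weights $\pi,\sigma$ with $\supp\sigma\subseteq\supp\pi$, define
\[
 D_\pi(\sigma)=\sum_{r\in\mathcal R}r^{-3/2}\sum_{e\in\supp\pi}\pi_e
 \left(\sqrt{\frac{\sigma_e}{\pi_e}}-\sqrt{\frac{\sigma(N(e,r))}{\pi(N(e,r))}}\right)^2 .
\]
Since $N(e,r)=E$ for $r\ge\diam E$, both expressions can be regarded as finite sums.

\begin{lemma}\label{lem:H}
\begin{enumerate}
\item[(a)] $H$ is continuous, homogeneous and concave, and $0\le H(\pi)\le C_0L|\pi|$.
\item[(b)] For $\supp\sigma\subseteq\supp\pi$, the derivative $\ell_\pi(\sigma)=\lim_{t\downarrow0}(H(\pi+t\sigma)-H(\pi))/t$ exists and is linear in $\sigma$. Moreover,
\[
 \ell_\pi(\pi)=H(\pi),\qquad \ell_\pi(\sigma)\ge H(\sigma)+D_\pi(\sigma).
\]
\item[(c)] If $\pi\ne0$ and $\pi_e=0$, then $(H(\pi+t\one_{\{e\}})-H(\pi))/t\to\infty$ as $t\downarrow0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $u\log(v/u)$, taken to be $0$ at $u=0$, is continuous, homogeneous, concave and nonnegative on $\{0\le u\le v\}$. So every summand of $H$ has these properties. For $\pi\neq0$, Jensen's inequality gives
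\[
 \sum_{e\in\supp\pi}\pi_e\log\frac{\pi(N(e,r))}{\pi_e}
 \le|\pi|\log\frac{\sum_e\pi(N(e,r))}{|\pi|}
 =|\pi|\log\frac{\sum_g\pi_g|N(g,r)|}{|\pi|}\le rL|\pi|.
\]
Multiply by $r^{-3/2}$ and sum over $r$.

(b) The function $H$ is smooth on the set of weights with the same support as $\pi$. This gives existence and linearity, and homogeneity gives $\ell_\pi(\pi)=H(\pi)$. Fix $r$ and $e\in\supp\pi$, and put $N=N(e,r)$, $u=\sigma_e/\pi_e$ and $v=\sigma(N)/\pi(N)$. The derivative of $\pi_e\log(\pi(N)/\pi_e)$ in the direction $\sigma$ is
\[
 \sigma_e\log\frac{\pi(N)}{\pi_e}-\sigma_e+\pi_ev.
\]
Subtracting $\sigma_e\log(\sigma(N)/\sigma_e)$ leaves $\pi_e(u\log(u/v)-u+v)$, where $u\log(u/v)=0$ if $u=0$. The inequality $\log z\ge1-1/z$ with $z=\sqrt{u/v}$ gives $u\log(u/v)\ge2u-2\sqrt{uv}$. So the difference is at least $\pi_e(\sqrt u-\sqrt v)^2$. Summing proves (b).

(c) Every summand of $H$ is nonnegative and superadditive, hence nondecreasing. For $r\ge\diam E$, the summand indexed by $(r,e)$ increases by $r^{-3/2}\,t\log((|\pi|+t)/t)$.
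\end{proof}

The next lemma says that $D_\pi(\sigma)$ controls how averages of $\sigma/\pi$ vary. Its constant does not depend on the metric or on $\pi$.

\begin{lemma}[Harnack-type inequality]\label{lem:harnack}
There is an absolute constant $C_1$ such that the following holds. Let $\supp\sigma\subseteq\supp\pi$ and $s\ge1$, and let $S\subseteq T\subseteq E$ satisfy $\pi(S)>0$ and $\diam T\le s$. Then
\[
 \left(\sqrt{\frac{\sigma(S)}{\pi(S)}}-\sqrt{\frac{\sigma(T)}{\pi(T)}}\right)^2
 \le\frac{C_1s^{3/2}D_\pi(\sigma)}{\pi(S)}.
\]
\end{lemma}

\begin{proof}
Write $D=D_\pi(\sigma)$ and $K=64b^{3/2}$. Let $f_e=\sigma_e/\pi_e$ on $\supp\pi$, and $f_e=0$ elsewhere.

\begin{claim}
Let $s=b^j$ for an integer $j\ge0$, and let $S\subseteq E$ have diameter at most $s$. Let $\alpha,\beta\le\pi_S$ be weights with $|\alpha|=|\beta|$, and let $0<\eta\le1$. Then
\[
 \ip\alpha f\le\exp(\eta)\ip\beta f+W,\qquad\text{where }W=Ks^{3/2}D/\eta.
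\]
\end{claim}

We prove the Claim by downward induction on $j$. The base consists of all $j$ with $b^j\ge\diam E$. We may assume $\pi(S)>0$. For $0\le k\le\rho+1$, put
\[
 S_k=\{g\in E:\dist(g,S)\le ks\},\qquad m_k=\pi(S_k).
\]
Each $S_k$ has diameter at most $(2\rho+3)s=bs$, and $|\alpha|=|\beta|\le m_0$.

For $e\in S$ and $1\le k\le\rho+1$ we have $S_{k-1}\subseteq N(e,ks)\subseteq S_k$. Hence the probability vector $P_k(e,\cdot)=\pi_{N(e,ks)}/\pi(N(e,ks))$ satisfies
\begin{equation}\label{eq:sandwich}
 \frac{\pi_{S_{k-1}}}{m_k}\le P_k(e,\cdot)\le\frac{\pi_{S_k}}{m_{k-1}}.
\end{equation}
A \emph{kernel} is a convex combination $P$ of $P_1,\dots,P_{\rho+1}$. For a weight $\gamma\le\pi_S$, write $\gamma P=\sum_{e\in S}\gamma_eP(e,\cdot)$. Since $ks\in\mathcal R$,
\[
 \sum_{e\in S}\gamma_e\Bigl(\sqrt{f_e}-\sqrt{\ip{P_k(e,\cdot)}f}\Bigr)^2\le(ks)^{3/2}D\le(bs)^{3/2}D.
\]
Apply \eqref{eq:square} with $t=\eta/4$, sum over $e$, and average over $k$. For every kernel $P$ we obtain
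\[
 \ip\gamma f\le\exp(\eta/4)\ip{\gamma P}f+\frac W8,\qquad
 \ip{\gamma P}f\le\exp(\eta/4)\ip\gamma f+\frac W8.
\]
As $\frac18+\frac14\exp(\frac14)+\frac18\exp(\frac34)<1$, it suffices to find kernels $P,Q$ with
\begin{equation}\label{eq:goal}
 \ip{\alpha P}f\le\exp(\eta/2)\ip{\beta Q}f+\frac W4.
\end{equation}
If $s\ge\diam E$, then $\alpha P_1=\beta P_1$, which settles the base. Now assume the Claim for $bs$. There are three cases.

\medskip\noindent\emph{Case 1: $m_\rho>b^2m_0$.}
Take $P=Q=P_{\rho+1}$. By \eqref{eq:sandwich}, both $b^2\alpha P$ and $b^2\beta P$ are at most $\pi_{S_{\rho+1}}$. Apply the induction hypothesis to them with parameter $\eta/2$, and divide by $b^2$. This gives
\[
 \ip{\alpha P}f\le\exp(\eta/2)\ip{\beta P}f+2b^{-1/2}W,
\]
and \eqref{eq:goal} follows from \eqref{eq:constants}.

\medskip\noindent\emph{Case 2: $m_\rho\le b^2m_0$ and $\eta>12\theta$.}
The $\rho/2$ ratios $m_{k+1}/m_{k-1}$ with $k=1,3,\dots,\rho-1$ have product at most $b^2$. So one of them is at most $\exp(2\theta)\le\exp(\eta/2)$. For this $k$, \eqref{eq:sandwich} gives
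\[
 \alpha P_k\le|\alpha|\frac{\pi_{S_k}}{m_{k-1}}
 \le\exp(\eta/2)\,|\beta|\frac{\pi_{S_k}}{m_{k+1}}\le\exp(\eta/2)\,\beta P_{k+1}.
\]
Since $f\ge0$, this proves \eqref{eq:goal}.

\medskip\noindent\emph{Case 3: $m_\rho\le b^2m_0$ and $\eta\le12\theta$.}
Put
\[
 P=Q=\frac1\rho\sum_{k=1}^\rho P_k,\qquad
 \nu=\frac1\rho\sum_{k=1}^\rho\frac{\pi_{S_{k-1}}}{m_k}.
\]
For every $e\in S$ we have
\begin{equation}\label{eq:common}
 0\le P(e,\cdot)-\nu\le\frac{2}{\rho m_0}\,\pi_{S_\rho}.
\end{equation}
The lower bound is immediate from \eqref{eq:sandwich}. For the upper bound, note that both $P(e,\cdot)$ and $\nu$ vanish outside $S_\rho$. Let $g\in S_\rho$, and let $l$ be least with $g\in S_l$. Then \eqref{eq:sandwich} gives
\[
 P(e,g)-\nu_g\le\frac{\pi_g}{\rho}\left(\sum_{i=\max(l-1,0)}^{\rho-1}\frac1{m_i}-\sum_{i=l+1}^{\rho}\frac1{m_i}\right)\le\frac{2\pi_g}{\rho m_0}.
\]
We also have
\[
 0\le1-|\nu|=\frac1\rho\sum_{k=1}^\rho\Bigl(1-\frac{m_{k-1}}{m_k}\Bigr)\le\frac1\rho\log\frac{m_\rho}{m_0}\le\theta.
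\]
Consider the three weights
\[
 \alpha'=\alpha P-|\alpha|\nu,\qquad\beta'=\beta P-|\beta|\nu,\qquad\gamma=(1-|\nu|)\,\beta P.
\]
They have the same total mass. Each is at most $\theta\pi_{S_\rho}$, by \eqref{eq:common}, $2/\rho\le\theta$ and $\beta P\le\pi_{S_\rho}$. Apply the induction hypothesis, with parameter $\eta'=\eta/(12\theta)\le1$, to the pairs $(\alpha'/\theta,\gamma/\theta)$ and $(\gamma/\theta,\beta'/\theta)$. After multiplication by $\theta$, each error term is
\[
 \theta K(bs)^{3/2}D/\eta'=12\theta^2b^{3/2}W\le W/8.
\]
Therefore
\begin{align*}
 \ip{\alpha P}f-\ip{\beta P}f=\ip{\alpha'}f-\ip{\beta'}f
 &\le\bigl(\exp(\eta')-\exp(-\eta')\bigr)\ip\gamma f+\frac W4\\
 &\le3\eta'\theta\ip{\beta P}f+\frac W4
 =\frac\eta4\ip{\beta P}f+\frac W4.
\end{align*}
This gives \eqref{eq:goal} and proves the Claim.

\medskip
Now let $S,T,s$ be as in the lemma. Put $C_1=Kb^{3/2}$ and $X=C_1s^{3/2}D/\pi(S)$. Let $u\ge v$ be the numbers $\sigma(S)/\pi(S)$ and $\sigma(T)/\pi(T)$ in decreasing order. Choose $j$ with $s\le b^j<bs$. Apply the Claim on the set $T$ to the weights $\pi_S$ and $(\pi(S)/\pi(T))\pi_T$, in the appropriate order. It gives $u\le\exp(\eta)v+X/\eta$ for all $0<\eta\le1$.

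If $u=v$ there is nothing to prove. Otherwise take $\eta=1-\sqrt{v/u}$. Then $\exp(\eta)v=\exp(\eta)(1-\eta)^2u\le(1-\eta)u$. Hence $(\sqrt u-\sqrt v)^2=\eta^2u\le X$.
\end{proof}

\section{The potential}\label{sec:potential}

Define the absolute constant
\[
 C_2=C_1\Bigl(3^{3/4}+\sum_{i\ge0}(24\cdot2^i)^{3/4}\,8^{(13-i)/2}\Bigr)^2<\infty.
\]
Fix $0<\varepsilon\le1$, and put
\[
 A=16C_2/\varepsilon,\qquad\Lambda=AC_0L+1=O(\varepsilon^{-1}\log\Gamma).
\]
For a nonempty set $Y\subseteq V$ and a weight $\sigma$, let
\[
 G_Y(\sigma)=\max\Bigl\{\sum_{y\in Y}\bigl(AH(\sigma^y)+\sigma^y(y)\bigr):\
 (\sigma^y)_{y\in Y}\text{ are weights with }\sum_{y\in Y}\sigma^y=\sigma\Bigr\}.
\]
By compactness, the maximum exists and $G_Y$ is upper semicontinuous. The function $G_Y$ is homogeneous. It is superadditive, because decompositions can be added and $H$ is superadditive. It is nondecreasing in $Y$, because some of the $\sigma^y$ may be zero. Finally,
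\begin{equation}\label{eq:G}
 AH(\sigma)+\max_{y\in Y}\sigma(y)\le G_Y(\sigma)\le\Lambda|\sigma|.
\end{equation}
The lower bound comes from decompositions with a single nonzero term, and the upper bound from Lemma~\ref{lem:H}(a).

A \emph{cluster} is a pair $(Y,T)$, where $\emptyset\ne Y\subseteq V$ and $T\subseteq E$, such that $E_y\subseteq T$ for all $y\in Y$. Its \emph{cost} at a weight $\pi$ is
\[
 G_Y(\pi_T)+\Lambda\,\varphi(\diam T)\,\pi(T),\qquad\text{where }\varphi(t)=1-(t+1)^{-1/2}.
\]
The function $\varphi$ is increasing and takes values in $[0,1)$.

A \emph{clustering} of $F\subseteq V$ is a family of clusters whose sets $Y$ partition $F$. The sets $T$ may overlap. Let $U_F(\pi)$ be the least total cost at $\pi$ of a clustering of $F$, with $U_\emptyset=0$. A clustering that attains this minimum is \emph{optimal at $\pi$}. Our potential is
\[
 \Psi_F(\pi)=AH(\pi)+U_F(\pi).
\]

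\begin{lemma}\label{lem:Psi}
The function $U_F$ is homogeneous, concave and upper semicontinuous. If $F'\subseteq F$, then $0\le\Psi_{F'}(\pi)\le\Psi_F(\pi)\le3\Lambda|\pi|$ for every weight $\pi$.
\end{lemma}

\begin{proof}
The function $U_F$ is the minimum of finitely many functions with the three stated properties. Deleting a vertex from the set $Y$ of its cluster, and discarding the cluster if $Y$ becomes empty, does not increase the cost. This gives monotonicity. For $F\ne\emptyset$, the single cluster $(F,E)$ costs at most $2\Lambda|\pi|$. Also $AH(\pi)\le\Lambda|\pi|$.
\end{proof}

In an optimal cluster, the weight of a ball around any vertex grows rapidly until the radius is comparable to the diameter of the cluster. Combined with Lemma~\ref{lem:harnack}, this gives an estimate that does not depend on the diameter.

\begin{lemma}\label{lem:rigid}
Let $\pi$ be positive, and let $(Y,T)$ belong to a clustering of $F$ that is optimal at $\pi$. Let $w$ be either $\pi$ or $\pi_T$. Then for every $y\in Y$ and every weight $\sigma$ with $\supp\sigma\subseteq\supp w$,
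\[
 \left|\sqrt{\sigma(y)}-\sqrt{\frac{\sigma(T)}{\pi(T)}\,\pi(y)}\right|\le\sqrt{C_2D_w(\sigma)}.
\]
\end{lemma}

\begin{proof}
Let $\delta=\diam T$. For integers $r\ge0$, put
\[
 S_r=\{e\in T:\dist(e,E_y)\le r\},\qquad m_r=\pi(S_r),\qquad g_r=G_Y(\pi_{S_r})/\Lambda.
\]
Then $S_0=E_y$, $m_0=\pi(y)>0$, $\diam S_r\le2r+1$ and $0\le g_r\le m_r$.

\medskip\noindent\emph{Step 1: growth.}
Fix $r$. Let $Y_1=\{z\in Y:E_z\cap S_r\ne\emptyset\}$ and $Y_2=Y\setminus Y_1$. Since each $E_z$ with $z\in Y$ lies in $T$ and has diameter at most $1$, the pair $(Y_1,S_{r+1})$ is a cluster. So is $(Y_2,T\setminus S_r)$, unless $Y_2=\emptyset$, in which case we omit it. Replacing $(Y,T)$ by these clusters cannot lower the cost. By the monotonicity of $G_Y$ in $Y$ and of $\varphi$,
\begin{align*}
 G_Y(\pi_T)+\Lambda\varphi(\delta)\pi(T)
 &\le\Lambda g_{r+1}+\Lambda\varphi(2r+3)m_{r+1}\\
 &\quad+G_Y(\pi_{T\setminus S_r})+\Lambda\varphi(\delta)\bigl(\pi(T)-m_r\bigr).
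\end{align*}
Superadditivity gives $G_Y(\pi_T)\ge\Lambda g_r+G_Y(\pi_{T\setminus S_r})$. Hence
\[
 g_r+\varphi(\delta)m_r\le g_{r+1}+\varphi(2r+3)m_{r+1}.
\]
Since $\varphi\le1$ and $m_{r+1}\ge m_r$, it follows that
\begin{equation}\label{eq:increment}
 \bigl(\varphi(\delta)-\varphi(2r+3)\bigr)m_r\le(g_{r+1}-g_r)+(m_{r+1}-m_r).
\end{equation}
Let $R\ge1$ be an integer with $24R\le\delta$. For $R\le r<2R$,
\[
 \varphi(\delta)-\varphi(2r+3)\ge(6R)^{-1/2}-(24R)^{-1/2}=(24R)^{-1/2}.
\]
Summing \eqref{eq:increment} over these $r$ gives $R(24R)^{-1/2}m_R\le g_{2R}+m_{2R}\le2m_{2R}$. Thus $m_{2R}\ge\sqrt R\,m_R/10$, which is at least $8m_R$ when $R\ge2^{13}$.

Let $J\ge0$ be the least integer with $24\cdot2^J>\delta$. As $m_r$ is nondecreasing, we conclude that
\begin{equation}\label{eq:growth}
 m_{2^i}\ge8^{\,i-13}m_0\qquad(0\le i\le J).
\end{equation}

\medskip\noindent\emph{Step 2: chaining.}
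Consider the chain
\[
 S_0\subseteq S_{2^0}\subseteq S_{2^1}\subseteq\dots\subseteq S_{2^J}\subseteq T.
\]
The set following $S_0$ has diameter at most $3$, and the set following $S_{2^i}$ has diameter at most $24\cdot2^i$. The weights $w$ and $\pi$ agree on all these sets. Apply Lemma~\ref{lem:harnack}, with $w$ in place of $\pi$, to each consecutive pair. By \eqref{eq:growth} and the triangle inequality,
\begin{align*}
 \left|\sqrt{\frac{\sigma(y)}{m_0}}-\sqrt{\frac{\sigma(T)}{\pi(T)}}\right|
 &\le\sqrt{\frac{C_1D_w(\sigma)}{m_0}}\Bigl(3^{3/4}+\sum_{i=0}^J(24\cdot2^i)^{3/4}\,8^{(13-i)/2}\Bigr)\\
 &\le\sqrt{\frac{C_2D_w(\sigma)}{m_0}}.
\end{align*}
Multiply by $\sqrt{m_0}=\sqrt{\pi(y)}$.
\end{proof}

Write $F-x$ for $F\setminus\{x\}$. If $x$ is much heavier than the rest of its cluster, then deleting it lowers the potential by a corresponding amount.

\begin{lemma}\label{lem:drop}
Let $\pi$ be positive and let $x\in F$. In a clustering of $F$ that is optimal at $\pi$, let $(Y,T)$ be the cluster with $x\in Y$. Put $\tau=\max_{y\in Y-x}\pi(y)$, with $\tau=0$ if $Y=\{x\}$. Then
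\[
 \Psi_F(\pi)-\Psi_{F-x}(\pi)\ge\pi(x)-(1+\varepsilon)\tau.
\]
\end{lemma}

\begin{proof}
Put $w=\pi_T$. By \eqref{eq:G}, $G_Y(w)\ge AH(w)+\pi(x)$. If $Y=\{x\}$, discarding the cluster saves at least $\pi(x)$. Otherwise, replace it by $(Y-x,T)$. It then suffices to show that
\[
 G_{Y-x}(w)\le AH(w)+(1+\varepsilon)\tau.
\]
Let $w=\sum_{y\in Y-x}\sigma^y$ be any decomposition into weights. Lemma~\ref{lem:rigid} and \eqref{eq:square} give
\[
 \sigma^y(y)\le(1+\varepsilon)\tau\,\frac{\sigma^y(T)}{\pi(T)}+\frac{2C_2}{\varepsilon}D_w(\sigma^y).
\]
Since $2C_2/\varepsilon\le A$, Lemma~\ref{lem:H}(b) yields
\[
 AH(\sigma^y)+\sigma^y(y)\le A\ell_w(\sigma^y)+(1+\varepsilon)\tau\,\frac{\sigma^y(T)}{\pi(T)}.
\]
The right-hand side is linear in $\sigma^y$. Its sum over $y$ is $A\ell_w(w)+(1+\varepsilon)\tau=AH(w)+(1+\varepsilon)\tau$.
\end{proof}

\section{Breaker's answer}

For $a\in\mathbb R^E$ and $F\subseteq V$, call the pair $(a,F)$ \emph{safe} if
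\[
 \ip a\sigma\ge\Psi_F(\sigma)\qquad\text{for every weight }\sigma.
\]
Lemma~\ref{lem:Psi} gives three facts.
\begin{enumerate}
\item[(S1)] The pair $(3\Lambda\one_E,V)$ is safe.
\item[(S2)] If $(a,F)$ is safe and $F'\subseteq F$, then $(a,F')$ is safe.
\item[(S3)] If $(a,F)$ is safe, then $a_e\ge0$ for every $e$. (Take $\sigma=\one_{\{e\}}$.)
\end{enumerate}

\begin{proposition}\label{prop:step}
Let $(a,F)$ be safe and let $x\in F$. Then at least one of the following holds.
\begin{enumerate}
\item[(i)] The pair $(a-\one_{E_x},\,F-x)$ is safe.
\item[(ii)] For some $y\in F-x$, the pair $(a-\one_{E_x}+(1+\varepsilon)^2\one_{E_y},\,F-x)$ is safe.
\end{enumerate}
\end{proposition}

\begin{proof}
There are finitely many alternatives, and each is a closed condition on $a$. So it suffices to prove the statement for $a+\kappa\one_E$ for every $\kappa>0$. We may therefore assume that $\ip a\sigma\ge\Psi_F(\sigma)+\kappa|\sigma|$ for all weights $\sigma$, with $\kappa>0$.

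\medskip\noindent\emph{Step 1: the most endangered weight.}
Put $\Phi(\sigma)=\ip a\sigma-\Psi_{F-x}(\sigma)$. This function is homogeneous and lower semicontinuous, and $\Phi(\sigma)\ge\kappa|\sigma|$. So it attains a minimum $\mu\ge0$ on the nonempty closed set $\{\sigma\ge0:\sigma(x)=1\}$. Let $\pi$ be a minimizer. By homogeneity and nonnegativity, $\Phi(\sigma)\ge\mu\,\sigma(x)$ for every weight $\sigma$. If $\mu\ge1$, then (i) holds. Assume from now on that $\mu<1$.

\medskip\noindent\emph{Step 2: other weights have extra slack.}
Let
\[
 Z(\sigma)=\ip a\sigma-U_{F-x}(\sigma)-\mu\,\sigma(x)=\Phi(\sigma)-\mu\,\sigma(x)+AH(\sigma).
\]
By Lemma~\ref{lem:Psi}, $Z$ is finite, homogeneous and subadditive. Moreover $Z\ge AH$ everywhere, with equality at $\pi$. Hence, for every weight $\sigma$ and every $t>0$,
\[
 Z(\sigma)\ge\frac{Z(\pi+t\sigma)-Z(\pi)}t\ge A\,\frac{H(\pi+t\sigma)-H(\pi)}t.
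\]
Let $t\downarrow0$. Since $Z$ is finite, Lemma~\ref{lem:H}(c) shows that $\pi$ is positive. Lemma~\ref{lem:H}(b) then gives $Z(\sigma)\ge AH(\sigma)+AD_\pi(\sigma)$. That is,
\begin{equation}\label{eq:slack}
 \Phi(\sigma)\ge\mu\,\sigma(x)+AD_\pi(\sigma)\qquad\text{for every weight }\sigma.
\end{equation}

\medskip\noindent\emph{Step 3: the choice of $y$.}
Take a clustering of $F$ that is optimal at $\pi$, and let $(Y,T)$ and $\tau$ be as in Lemma~\ref{lem:drop}. Since $(a,F)$ is safe and $\pi(x)=1$,
\[
 \mu=\Phi(\pi)\ge\Psi_F(\pi)-\Psi_{F-x}(\pi)\ge1-(1+\varepsilon)\tau.
\]
So $h=(1-\mu)/(1+\varepsilon)$ satisfies $0<h\le\min(1,\tau)$. In particular $Y\ne\{x\}$. Choose $y\in Y-x$ with $\pi(y)=\tau$.

Let $\sigma$ be any weight, and write $\lambda=\sigma(T)/\pi(T)$ and $D=D_\pi(\sigma)$. Apply Lemma~\ref{lem:rigid} with $w=\pi$, first to $x$ and then to $y$:
\[
 \sqrt{h\,\sigma(x)}\le\sqrt{h\lambda}+\sqrt{C_2D}
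 \le\sqrt{\tau\lambda}+\sqrt{C_2D}\le\sqrt{\sigma(y)}+2\sqrt{C_2D}.
\]
By \eqref{eq:square}, $h\,\sigma(x)\le(1+\varepsilon)\sigma(y)+8C_2D/\varepsilon$. Multiplying by $1+\varepsilon\le2$ gives
\[
 (1-\mu)\sigma(x)\le(1+\varepsilon)^2\sigma(y)+AD.
\]
Together with \eqref{eq:slack}, this yields $\Phi(\sigma)-\sigma(x)+(1+\varepsilon)^2\sigma(y)\ge0$ for every weight $\sigma$. This is (ii).
\end{proof}

\section{Proofs of the results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Breaker maintains a vector $a$ such that $(a,F)$ is safe, where $F$ is the set of free vertices. He starts with $a=3\Lambda\one_E$, using (S1).

When Maker claims $x$, Breaker updates $a$ as in Proposition~\ref{prop:step}. In case (i) he claims an arbitrary free vertex, if there is one. Otherwise he claims the vertex $y$ given by (ii). By (S2) the invariant is preserved. This includes the case where $x$ was the last free vertex, since then (i) must hold.

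By (S3), after each of Breaker's moves and at the end of the game,
\[
 0\le a_e\le3\Lambda-|M\cap e|+(1+\varepsilon)^2|B\cap e|\qquad\text{for every }e\in E.
\]
Now $(1+\varepsilon)^2\le1+3\varepsilon$, and $\Lambda=O(\varepsilon^{-1}\log\Gamma)$ with an absolute implied constant. Running the argument with $\varepsilon/3$ in place of $\varepsilon$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nc}]
An $n$-uniform hypergraph of maximum degree $\Delta\ge1$ is $n\Delta$-local. Use Theorem~\ref{thm:main} with $\varepsilon=1$. If Maker claims a whole edge, then $n\le C\log(n\Delta)$.

Choose $n_0$ such that $n<\exp(n/(2C))$ for all $n\ge n_0$, and let $c=\min\{\exp(1/(2C)),2^{1/n_0}\}$. Suppose $\Delta\le c^n$. If $n\ge n_0$, then $C\log(n\Delta)<n$, so Breaker wins. If $2\le n<n_0$, then $\Delta<2$. The edges are then disjoint, and Breaker wins by pairing.
\end{proof}

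\begin{proof}[Proof of Corollary~\ref{cor:disc}]
Take $C'=(C+1)/2$. If $\log\Gamma>n$, the statement is trivial. Otherwise use Theorem~\ref{thm:main} with $\varepsilon=\sqrt{(\log\Gamma)/n}$. At the end of the game,
\[
 |e|-2|B\cap e|=|M\cap e|-|B\cap e|\le\varepsilon n+\frac{C\log\Gamma}\varepsilon=(C+1)\sqrt{n\log\Gamma}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:degree}]
For each vertex $v$, choose a set $F_v$ of exactly $d$ edges containing $v$. Every edge lies in at most $r$ of these sets. So the sets $F_v$ form a $d$-uniform, $rd$-local hypergraph on the board. Apply Corollary~\ref{cor:disc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:biased}]
(a) We may assume $k\ge1$ and $\log\Gamma\le n$. Breaker keeps $kq$ vectors $a^{ij}$, for $1\le i\le q$ and $1\le j\le k$. Each is initially $3\Lambda\one_E$. The invariant is that every $(a^{ij},F)$ is safe before each turn of Maker, where $F$ is the free set.

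Suppose Maker claims $x_1,\dots,x_q$ (possibly fewer in the last turn). Breaker treats the corresponding pairs $(i,j)$ one at a time. Let $F'$ be the free set when he reaches $(i,j)$. By (S2), the pair $(a^{ij},F'\cup\{x_i\})$ is safe. He applies Proposition~\ref{prop:step} to this pair and $x_i$, updates $a^{ij}$, and claims $y\in F'$ if alternative (ii) is used. This takes at most $kq\le p$ moves, and he plays any remaining moves arbitrarily. The invariant is preserved by (S2).

Each vertex of Maker is charged to exactly $k$ vectors, and each vertex of Breaker is credited to at most one. Summing the inequalities $a^{ij}_e\ge0$ at the end gives
\[
 k|M\cap e|\le(1+3\varepsilon)|B\cap e|+3kq\Lambda.
\]
Hence $k|e|\le(k+1)|B\cap e|+3\varepsilon n+3kq\Lambda$. Take $\varepsilon=\sqrt{(\log\Gamma)/n}$.

(b) This is a variant of the box game of Chv\'atal and Erd\H os~\cite{CE}. Call an edge \emph{$i$-good} if Maker owns exactly $i$ of its vertices and Breaker owns at most $ki$. At Maker's first turn, all but at most $p$ edges are $0$-good.

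Suppose that it is Maker's turn, that $i<\lfloor n/(k+1)\rfloor$, and that there is a family of $N$ edges that are $i$-good. Maker starts a new phase. Call a member of the family \emph{spoiled} once Breaker has claimed $k+1$ of its vertices during this phase. As long as possible, Maker chooses $q$ unspoiled members that he has not yet visited in this phase, and claims one vertex in each. Such members have a free vertex, since $i+ki+k<n$.

If the phase lasts $t$ rounds, at most $pt/(k+1)$ members are spoiled. So $N<qt+pt/(k+1)+q$, and at the end of the phase at least $(q-p/(k+1))t$ members are $(i+1)$-good. Since $q>p/(k+1)$, this number tends to infinity with $N$. Thus, with enough edges initially, Maker completes $\lfloor n/(k+1)\rfloor$ phases with a good edge remaining.
\end{proof}

\section{Sharpness and remaining questions}\label{sec:remarks}

The error term in Corollary~\ref{cor:disc} has the right order for large $n$ and integers $\Gamma$ with $n^2\le\Gamma\le2^n$. This follows from the standard random construction. On a board of size $2n$, take $\Gamma$ independent uniformly random $n$-sets as edges. For a fixed $n$-set $M$, and $0\le t\le n/4$ with $n/2+t$ an integer, Stirling's formula gives
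\[
 \Pr\bigl(|M\cap e|=n/2+t\bigr)=\binom n{n/2+t}^2\Big/\binom{2n}n\ge n^{-1/2}\exp\bigl(-O(1+t^2/n)\bigr).
\]
When $t$ is a sufficiently small constant multiple of $\sqrt{n\log\Gamma}$, this is $\Omega(\Gamma^{-3/8})$. The probability that no edge meets $M$ in $n/2+t$ vertices is then $\exp(-\Omega(\Gamma^{5/8}))<4^{-n}$. By the union bound, some choice of edges works for every $n$-set $M$. On that hypergraph Breaker ends with only $n/2-\Omega(\sqrt{n\log\Gamma})$ vertices of some edge, however he plays.

Several questions are not settled here. Our constant $c$ is very close to $1$, so the stronger forms of the Neighborhood Conjecture, with maximum degree $(2-o(1))^n$, remain open. Our bounds are one-sided: Breaker gets at least his share of every edge, whereas the global criteria of~\cite{AKSS,MWY} also bound his share from above. We do not claim that the strategy can be computed in polynomial time. Finally, the worst-case deficit in the degree game on $d$-regular graphs is now known to lie between $\Omega(\sqrt d)$, by Beck's result for complete graphs~\cite{Beck94}, and $O(\sqrt{d\log d})$. The same gap is open for complete graphs.

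\end{document}
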